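\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\vp}{\varphi}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}

\title[Sharp flattening of Frostman measures]{Sharp $L^2$-Flattening of Frostman Measures on Curved Hypersurfaces and Non-degenerate Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

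\begin{document}

\begin{abstract}
Let $\nu$ be an $s$-Frostman measure on a hypersurface in $\R^d$ with non-vanishing Gaussian curvature. For large $p$, we find the optimal exponent in the bound for $\norm{\hat\nu}^p_{L^p(B(R))}$, for every $d$, every $s$ and every signature. On paraboloids with $d\geq4$, lattices are not extremal. We show that they are extremal for the Hausdorff dimension of iterated sumsets. We also obtain the optimal bound on all non-degenerate curves in $\R^d$ when $s>1/2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of Main results}
A probability measure $\nu$ on $\R^d$ is \emph{$s$-Frostman}, with constant $A$, if $\nu(B(x,r))\leq Ar^s$ for all $x$ and $r>0$. Let us say that $\nu$ \emph{flattens to dimension $D$} if
\begin{equation}\label{eq:flat}
\forall\e>0\quad\exists p>1\quad\forall R\geq1:\quad \norm{\hat\nu}^p_{L^p(B(R))}=O_\e(R^{d-D+\e}).
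\end{equation}
Algom and Khalil \cite{AK} proved that self-similar measures, lifted to non-degenerate curves, flatten to dimension $d$. This paper determines how much flattening is forced by curvature alone, when nothing is known about the measure except its Frostman exponent.

For an integer $n\geq0$, put $F_n(s)=0$ if $s\leq0$, and
\[
F_n(s)=\min\Big(\{1\}\cup\Big\{\frac{\max\{s,\,2s-n+k\}}{k}:k=1,\dots,n\Big\}\Big)\qquad\text{if }s>0.
\]

\begin{thm}\label{thm:hyp}
Let $d=n+1\geq2$, and let $M$ be a compact subset of a connected $C^2$ hypersurface in $\R^d$ with non-vanishing Gaussian curvature. Let $m$ be the smaller of the numbers of positive and of negative principal curvatures. Then for $0<s\leq n$, every $s$-Frostman measure on $M$ flattens to dimension
\[
D=s+F_{n-2m}(s-m).
\]
For all $n,m,s$, this value of $D$ is best possible on the graph of a quadratic form.
\end{thm}

Consider the sphere or the paraboloid, where $m=0$. If $s\geq n/2$ then $D=s+1$. For $s<n/2$, lattice points on the paraboloid suggest the value $s+2s/n$. This is correct for $n\leq2$, but it is too large for every $n\geq3$ and every $s<n/2$. For example, $D=s+s/(n-1)$ if $n\geq2$ and $s\leq1$.

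The lattice value does govern Hausdorff dimension. Write $pE$ for the $p$-fold sumset of $E$.

\begin{thm}\label{thm:haus}
Let $M$ be as in Theorem \ref{thm:hyp} with $m=0$, and let $E\subset M$ be a Borel set with $\dim_HE=s$. Then
\[
\lim_{p\to\infty}\dim_H(pE)\geq s+\min\{1,\,2s/n\}.
\]
For all $n$ and $s$, equality holds for some compact subset of the paraboloid.
\end{thm}

Our third result is set on the curves of \cite{AK}. A $C^d$ curve $\g$ in $\R^d$ is \emph{non-degenerate} if $\g'(x),\dots,\g^{(d)}(x)$ are linearly independent for all $x$.

\begin{thm}\label{thm:curve}
Let $d\geq2$ and $1/2<s\leq1$. Every $s$-Frostman measure on a compact arc of a non-degenerate curve in $\R^d$ flattens to dimension $D=d-1+s$. This is best possible on every such arc.
\end{thm}

In Theorems \ref{thm:hyp} and \ref{thm:curve}, the exponent $p$ does not depend on the measure, and the implicit constant depends on the measure only through its Frostman constant. The proof gives no useful bound on $p$. It also leaves open the case of curves with $d\geq3$ and $s\leq1/2$.

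Let $s_\delta(\lambda)=\sum_Q\lambda(Q)^2$, the sum being over a grid of cubes of side $\delta$. By Plancherel's theorem (see \cite[\S2.6]{AK}),
\begin{equation}\label{eq:planch}
s_\delta(\lambda)\asymp_d\delta^d\norm{\hat\lambda}^2_{L^2(B(1/\delta))}.
\end{equation}
Thus \eqref{eq:flat} says that the $L^2$-dimension of $\nu^{*p}$ has limit at least $D$. It also implies that a single convolution with $\nu$ improves any measure whose $L^2$-dimension is below $D$.

\begin{cor}
Let $\nu$ and $D$ be as in Theorem \ref{thm:hyp} or \ref{thm:curve}. For every $\alpha>0$ there is $\eta>0$ such that, for all small $\delta$ and all compactly supported probability measures $\lambda$,
\[
s_\delta(\lambda)\geq\delta^{D-\alpha}\quad\Longrightarrow\quad s_\delta(\lambda*\nu)\leq\delta^\eta s_\delta(\lambda).
\]
\end{cor}
\begin{proof}
Take $\e=\alpha/2$ in \eqref{eq:flat}, and $\eta=\alpha/(2p+4)$. Then $|\hat\nu|\leq\delta^\eta$ on $B(1/\delta)$, apart from a set of volume $O(\delta^{D-d-\alpha+2\eta})$. By \eqref{eq:planch}, $s_\delta(\lambda*\nu)\ll\delta^{2\eta}s_\delta(\lambda)$.
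\end{proof}

\subsection{Prior results}
The problem originates with Orponen \cite{Orp}, who conjectured that $s$-Frostman measures on the parabola flatten to dimension $\min\{3s,s+1\}$, and showed that no more is possible. Orponen, Puliatti and Py\"or\"al\"a \cite{OPP} proved this, together with the corresponding statement about sumsets. Their proof straightens the translates of the parabola into lines and applies the Furstenberg set theorem of Ren and Wang \cite{RW}. General planar curves were studied by Dasu and Demeter \cite{DD} and by Orponen, Py\"or\"al\"a and Yi \cite{OPY}. Recently, Zhao and Zhao \cite{ZZ} showed that $p=6$ suffices on every $C^2$ planar curve with non-zero curvature. Our theorems are therefore new only for $d\geq3$. There, the sharp results we know of concern two surfaces with a single curved direction: the cone in $\R^3$, treated by Demeter \cite{Dem}, and the parabolic cylinder \cite{ZZ}.

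Flattening to the full dimension $d$ needs more than a Frostman condition. Khalil \cite{Kh} obtained it for measures that do not concentrate near hyperplanes at most scales and locations. Measures on curves fail this condition, and this motivated \cite{AK}. Algom and Orponen \cite{AO} then treated uniformly perfect measures on convex planar graphs.

We use neither incidence estimates nor decoupling, but several ideas are borrowed. The passage from sumsets to $L^2$ norms follows Bourgain and Gamburd \cite{BG}, as does \cite{OPP}. Attaching a subspace to each scale comes from Hochman's inverse theorem \cite{Hoch}. Gaussian smoothing is used to compare entropy with variance by Kittle and Kogler \cite{KK}. Lemma \ref{lem:mac} is a form of Macbeath's continuous $\alpha+\beta$ theorem \cite{Mac}, another form of which is used in \cite{ZZ} alongside the Furstenberg set theorem. Our extremal measures resemble Du's examples for a different problem \cite{Du}, in being lattices in only some of the variables.

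\subsection{On the proof of Theorems \ref{thm:hyp}--\ref{thm:curve}}\label{sec:outline}
We work with a map $\g$, defined near $[0,1]^n$, of one of two kinds.
\begin{itemize}
\item[(H)] $d=n+1$ and $\g(x)=(x,\vp(x))$, where $\vp$ is $C^2$. The Hessian of $\vp$ is invertible and has $n-m$ positive eigenvalues, with $m\leq n/2$.
\item[(C)] $n=1$, and $\g$ is a bi-Lipschitz non-degenerate curve in $\R^d$.
\end{itemize}
In case (H), call a probability measure $\mu$ on $[0,1)^n$ \emph{$(\theta,c_0)$-transverse} if every Borel set of measure greater than $\theta$ contains points $y_0,\dots,y_n$ with
\[
\sum_{l=1}^n\ip{\nabla\vp(y_l)-\nabla\vp(y_0),x-x'}^2\geq c_0|x-x'|^2\qquad\text{for all }x,x'\in\supp\mu.
\]
Let $N_\delta(\cdot)$ denote the $\delta$-covering number. The main step is the following estimate at a single scale.

\begin{thm}\label{thm:sum}
Fix $\g$, $0<s\leq n$ and $\e>0$. In each of the cases below there are $\eta>0$ and $p\in\N$ such that, for all small $\delta$, the following holds. If $\mu$ is $s$-Frostman with constant $\delta^{-\eta}$, and $A\subset[0,1)^n$ has $\mu(A)=1$, then
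\[
N_\delta(p\,\g(A))\geq\delta^{-D+\e}.
\]
\begin{enumerate}
\item Case (H), with $D=s+F_{n-2m}(s-m)$.
\item Case (H), with $D=s+\min\{1,2s/n\}$, for $(\theta,c_0)$-transverse $\mu$. Here $\theta>0$ is determined by $\g,s,\e$, while $c_0>0$ is arbitrary but is fixed before $p$ and $\delta$.
\item Case (C), with $s>1/2$ and $D=d-1+s$.
\end{enumerate}
\end{thm}

The three theorems follow from this, except for the claims of optimality, which are proved in Section \ref{sec:sharp}.

\begin{proof}[\textbf{Proof of Theorems \ref{thm:hyp}--\ref{thm:curve} assuming Theorem \ref{thm:sum}}]
After cutting into finitely many pieces and applying similarities, we need only consider measures $\g\mu$ with $\mu$ an $s$-Frostman probability measure on $[0,1)^n$. (To keep the constants uniform, complete each piece to a probability measure with a multiple of Lebesgue measure.)

Let $\mu_1,\dots,\mu_b$ be such measures. Suppose that every average $\frac1b\sum\mu_l'$ of normalized restrictions $\mu'_l$ of the $\mu_l$ falls under a fixed case of Theorem \ref{thm:sum}. We claim that for some even $P$,
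\begin{equation}\label{eq:multi}
\int_{B(R)}\prod_{l=1}^b|\widehat{\g\mu_l}|^P\ll R^{d-D+2\e}.
\end{equation}
With $b=1$, this gives Theorems \ref{thm:hyp} and \ref{thm:curve}.

Put $\delta=1/R$. Let $\nu_l$ be the image of $\g\mu_l$ under rounding to $\delta\Z^d$. Let $\sigma_0$ be the convolution of all the $\nu_l$ and their reflections, and let $\sigma_{k+1}=\sigma_k*\sigma_k$. By \eqref{eq:planch}, it suffices to find $k_0$ such that $\norm{\sigma_{k_0}}_2^2\leq\delta^{D-2\e}$ for all small $\delta$. If this bound fails, then some $k<k_0$ has $\norm{\sigma_{k+1}}_2\geq K^{-1}\norm{\sigma_k}_2$, where $K=\delta^{-d/k_0}$. For a symmetric probability measure with this property, the weighted Balog--Szemer\'edi--Gowers lemma \cite[Lemma 1.4.1]{Tao} gives a $K^{O(1)}$-approximate subgroup $\Lambda$ with $|\Lambda|\leq K^{O(1)}\norm{\sigma_k}_2^{-2}$, some translate of which has $\sigma_k$-mass at least $K^{-O(1)}$.

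Each $\nu_l$ is a convolution factor of $\sigma_k$, so it too gives mass at least $K^{-O(1)}$ to a translate of $\Lambda$. Let $A_l\subset[0,1)^n$ be the preimage of that translate. The average of the normalized measures $\mu_l|_{A_l}$ is $s$-Frostman with constant $O(K^{O(1)})$, while
\[
N_\delta\big(p\,\g(A_1\cup\dots\cup A_b)\big)\ll_{p,b}|p\Lambda|\leq K^{O(p)}\delta^{-D+2\e}.
\]
For large $k_0$ this contradicts Theorem \ref{thm:sum}, and \eqref{eq:multi} follows.

For Theorem \ref{thm:haus}, decrease $s>0$ slightly and take an $s$-Frostman measure $\mu$ with compact support in $\g^{-1}E$. Let $\Pi$ be an affine subspace of least dimension $k$ with $\mu\{\nabla\vp\in\Pi\}>0$, and restrict $\mu$ to this set. Since $\vp$ is strongly convex, $\nabla\vp$ is injective, so $k\geq1$. Proper affine subspaces of $\Pi$ are null for the image of $\mu$ under $\nabla\vp$. Hence we can choose $b>n/\theta$ points of $\supp\mu$ such that the gradients at any $k+1$ of them are affinely independent. Let $\mu_1,\dots,\mu_b$ be the normalized restrictions of $\mu$ to small balls about these points.

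A set to which $\frac1b\sum\mu_l'$ gives mass greater than $\theta$ contains points $y_0,\dots,y_n$ from $n+1$ different sets $\supp\mu_l$. If $\pi$ is the orthogonal projection to the direction of $\Pi$, then $\sum_l\ip{\nabla\vp(y_l)-\nabla\vp(y_0),v}^2\gg|\pi v|^2$, with a constant independent of the $y_l$. Moreover, for $x,x'\in\supp\mu$,
\[
|x-x'|^2\ll\ip{\nabla\vp(x)-\nabla\vp(x'),x-x'}\ll|x-x'|\,|\pi(x-x')|.
\]
So all these averages are $(\theta,c_0)$-transverse for a single $c_0$. By \eqref{eq:multi}, the measure $(\g\mu_1*\dots*\g\mu_b)^{*P/2}$ has finite $t$-energy for $t<D-2\e$. It is carried by an iterated sumset of $E$.
\end{proof}

We now describe the proof of Theorem \ref{thm:sum}. Let $W$ be a sum of many independent samples of $\g\mu$. One more summand adds little entropy. We deduce that $W$ has little Fisher information in the directions in which $\g\mu$ branches, at most locations and most \emph{pairs} of scales (Section \ref{sec:boxes}).

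For a hypersurface this has the following consequence. Suppose that near $x$, the measure $\mu$ branches along a subspace $V_i$ at scale $\rho^i$, and along $V_j$ at scale $\rho^j$. If the Hessian pairs $V_i$ and $V_j$ non-trivially, then $W$ has nearly full entropy in the normal direction at scale $\rho^{i+j}$. This holds for most pairs $(i,j)$, and the arithmetic removal lemma lets us assume that it holds for all of them. What remains is an extremal problem about sums of \emph{sets of scales}, whose solution is $F_n$ (Section \ref{sec:hyp}).

A curve has $d-1$ normal directions, and missing entropy can pass from one to another as the scales vary. It can pass only towards the lower derivatives of $\g$, and this permits a transport argument (Section \ref{sec:curve}).

\subsection{Notation}
We write $A\ll B$ or $A=O(B)$ if $|A|\leq CB$. In Sections \ref{sec:boxes}--\ref{sec:curve}, $C$ depends only on $\g$, on $s$, and on the parameters shown in subscripts. The Lebesgue measure of $A\subset\R$ is $|A|$, and $P_V$ is the orthogonal projection to $V$. Given $\rho$ with $1/\rho\in\N$, let $\D_i$ be the partition into grid cubes of side $\rho^i$, and $\D_i(x)$ the cube containing $x$. The normalized restriction of $\mu$ to $I$ is $\mu_I$; cubes of measure zero are ignored. Vectors are compared coordinatewise, and symmetric matrices as quadratic forms.

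\section{Preliminaries}

\subsection{Entropy and Fisher information}
Let $W$ be a bounded random vector in $\R^d$, and let $G_\Sigma$ be an independent centered Gaussian with covariance $\Sigma>0$. Define $H(W;\Sigma)$ to be the mutual information $I(W;W+G_\Sigma)$. The \emph{score} of $W+G_\Sigma$ is the gradient of the logarithm of its density, evaluated at $W+G_\Sigma$. It equals $-\Sigma^{-1}\E[G_\Sigma\mid W+G_\Sigma]$, and its covariance is the Fisher matrix $J(W;\Sigma)$.

We use the following standard facts; see \cite{DCT,PV}. In them, $Y$ is bounded and independent of $W$.
\begin{itemize}
\item[(E1)] $H(W;\Sigma)$ is smooth in $\Sigma$, and $dH=\frac12\tr\big((J(W;\Sigma)-\Sigma^{-1})\,d\Sigma\big)$ (de Bruijn's identity).
\item[(E2)] $0\leq J(W+Y;\Sigma)\leq J(W;\Sigma)\leq\Sigma^{-1}$. Also, $J$ is non-increasing in $\Sigma$ and convex in the law of $W$.
\item[(E3)] The increment
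\[
\Delta(Y;\Sigma):=H(W+Y;\Sigma)-H(W;\Sigma)=I(Y;W+Y+G_\Sigma)
\]
is non-negative and concave in the law of $Y$. It does not increase if $\Sigma$ is increased, or if an independent summand is added to $W$.
\item[(E4)] $H$ is non-increasing in $\Sigma$ and invariant under affine changes of coordinates. Up to $O_d(1)$, $H(W;r^2\Id)$ is the Shannon entropy of $W$ with respect to a grid of side $r$.
\end{itemize}
We write $H(\,\cdot\,;\D_i)$ for Shannon entropy with respect to $\D_i$.

\subsection{Small entropy increments force small Fisher information}
The next lemma plays the role of an inverse theorem.

\begin{lem}\label{lem:fisher}
Let $(Y,Y')$ be a pair of bounded random vectors with the same law, the pair being independent of $W$. Suppose that $|\Sigma^{-1/2}(Y-Y')|\leq a\leq1$ almost surely. Then
\[
\E\ip{J(W;\Sigma)(Y-Y'),Y-Y'}\ll_da\,\big(\Delta(Y;\Sigma/2)-\Delta(Y;\Sigma)\big)^{1/2}+a^3.
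\]
\end{lem}
\begin{proof}
Let $\Delta_0=\Delta(Y;\Sigma/2)-\Delta(Y;\Sigma)$. By (E1) there is $t\in[1/2,1]$ with
\[
\tr\big(t\Sigma\,(J(W;t\Sigma)-J(W+Y;t\Sigma))\big)\leq4\Delta_0.
\]
Change coordinates so that $t\Sigma=\Id$, and put $J=J(W;\Id)\geq J(W;\Sigma)$.

Fix $v$ with $|v|\leq2$, and let $\zeta$ be an independent uniform sign. Put $J_v=J(W+\zeta v/2;\Id)$ and $d_v=\tr(J-J_v)\in[0,d]$. Let $\psi$ and $\psi_v$ be the scores of $W+G$ and $U=W+\zeta v/2+G$, where $G=G_{\Id}$. Since $\psi_v=\E[\psi\mid U]$, we have $\E|\psi-\psi_v|^2=d_v$. As $\E[\zeta\psi]=0$, it follows that $|\E[\zeta\psi_v]|\leq d_v^{1/2}$. On the other hand,
\[
\E[\zeta\mid W,U]=\tanh\big(\tfrac12\ip{v,U-W}\big)=\tfrac12\ip{v,G}+O\big(|v|^2(1+|G|^2)\big).
\]
Since $\psi_v=-\E[G\mid U]$, this gives $\E[\zeta\psi_v]=-\frac12J_vv+O_d(|v|^2)$. Therefore
\[
\ip{Jv,v}\leq|v|\,|J_vv|+d_v|v|^2\ll_d|v|\,d_v^{1/2}+|v|^3.
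\]
The law of $Y$ is the average of the measures $\frac12(\delta_Y+\delta_{Y'})$. So the convexity in (E2) gives $\E\,d_{Y-Y'}\leq4\Delta_0$. Now take $v=Y-Y'$, which has length at most $\sqrt2a$, and average.
\end{proof}

\subsection{Directions of branching}

\begin{lem}\label{lem:dir}
Given $n$ and $c,\theta\in(0,1)$, there is $C_1$ with the following property. For every $\rho$ and every probability measure $\lambda$ on $[0,1)^n$, one can assign a linear subspace $V(Q)\subset\R^n$ to each cube $Q\in\D_1$ in $[0,1)^n$ so that:
\begin{enumerate}
\item for each $k$, at most $C_1\rho^{-k}$ cubes have $\dim V(Q)=k$;
\item for each unit vector $w$ and $t\in\R$,
\[
\lambda\{x:|\ip{x,w}-t|\leq\rho,\ |P_{V(\D_1(x))}w|>c\}\leq\theta.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Put $\theta_k=\omega^{n-k}$ for a small $\omega>0$. For $k=0,\dots,n-1$ in turn, repeat the following step as long as possible. Find an affine $k$-plane $\Pi$ such that the unassigned cubes meeting its $\rho$-neighborhood have total mass greater than $\theta_k$. Make these cubes a \emph{class}, and assign to them the direction of $\Pi$. The cubes left at the end form one class with $\Pi=\R^n$. There are at most $1/\theta_k$ classes of dimension $k$, which gives (1).

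Consider a class of dimension $k$ with $|P_Vw|>c$; in particular $k\geq1$. Its points with $|\ip{x,w}-t|\leq\rho$ lie within $O_n(\rho/c)$ of the $(k-1)$-plane $\Pi\cap\{\ip{\cdot,w}=t\}$. They are thus covered by the $\rho$-neighborhoods of $O_{n,c}(1)$ planes of dimension $k-1$. Their cubes were unassigned when stage $k-1$ ended, so their mass is $O_{n,c}(\theta_{k-1})$. The total over all classes is $O_{n,c}(\omega)$, which is at most $\theta$ for small $\omega$.
\end{proof}

\subsection{Sumsets in an interval}

\begin{lem}\label{lem:mac}
Let $0\leq\zeta<1$, and suppose that $Z\subset\R$ satisfies
\begin{equation}\label{eq:thin}
|Z\cap[1-u,1]|\leq\zeta u\qquad\text{for all }u\in[0,1].
\end{equation}
Let $A,B\subset(0,1)$ be finite unions of open intervals with $(A+B)\cap[0,1]\subset Z$. Put $a=\inf(A\cup\{1\})$ and $b=\inf(B\cup\{1\})$. Then $A$ and $1-B$ are disjoint, and
\[
|A\cap[0,1-b]|+|B\cap[0,1-a]|\leq\zeta\max\{1-a-b,0\}.
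\]
\end{lem}
\begin{proof}
The open set $A+B$ cannot contain $1$, by \eqref{eq:thin}. This is the first claim. The second is trivial if $a+b\geq1$. Otherwise, list the components of $A\cap(a,1-b)$ and $(1-B)\cap(a,1-b)$ from left to right. The list starts with a component of the first set and ends with one of the second. Cut it into blocks, each made of a run $A'$ from the first set followed by a run $B'$ from the second. If a block has diameter $u$, then $1+A'-B'\subset Z\cap[1-u,1]$. By the Brunn--Minkowski inequality, $|A'|+|B'|\leq\zeta u$. Sum over the blocks.
\end{proof}

We also need Green's arithmetic removal lemma.

\begin{thm}[{\cite[Theorem 1.5]{Green}}]\label{thm:green}
For each $\omega>0$ there is $\kappa>0$ with the following property. Let $A,B,C$ be subsets of a finite abelian group $G$, with at most $\kappa|G|^2$ solutions of $a+b=c$. Then one can remove at most $\omega|G|$ elements from each set so that no solutions remain.
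\end{thm}

\section{Entropy of convolution powers on osculating boxes}\label{sec:boxes}

This section contains the part of the proof of Theorem \ref{thm:sum} common to all three cases.

\subsection{Parameters and boxes}
Fix a small $c\in(0,n^{-1/2})$, depending only on $\g$; it is specified in Lemma \ref{lem:coupled}. We then choose
\[
\kappa\text{ small},\qquad\rho\text{ small},\qquad\tau\in\N\text{ large},\qquad\delta\text{ small},
\]
each depending on $\g,s,\e$ and the preceding ones. In case (2), $\tau$ and $\delta$ also depend on $c_0$. Put
\[
\theta=\kappa^2,\qquad\eta=\kappa/4,\qquad p=\tau^4,\qquad\rho^{N+1}<\delta\leq\rho^N,\qquad L=\lfloor\kappa N\rfloor.
\]
Terms $o(1)$ tend to zero as $N\to\infty$, uniformly in $\mu$. Let $W$ be the sum of $p$ independent samples of $\g\mu$. Since $W\in p\,\g(A)$, it suffices to prove
\begin{equation}\label{eq:goal}
H(W;\D_N)\geq(D-\e/2)\,N\log(1/\rho).
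\end{equation}

For each $I\in\D_i$, apply Lemma \ref{lem:dir} to $\mu_I$ rescaled to the unit cube. This defines subspaces $V_i(x)$, $i\geq0$, depending only on $\D_{i+1}(x)$. For $x$ outside a set of measure $o(1)$,
\begin{equation}\label{eq:dim}
\sum_{i<l}\dim V_i(x)\geq sl-\kappa N\qquad\text{for all integers }0\leq l\leq dN.
\end{equation}
Indeed, for given $l$ this fails on at most $((n+1)C_1)^l\rho^{-sl+\kappa N}$ cubes of $\D_l$. Their total mass is $O\big(((n+1)C_1)^{dN}\rho^{\kappa N/2}\big)$, which is exponentially small in $N$ if $\rho$ is small.

For $I\in\D_i$ and $j\geq i$, an \emph{$(I,j)$-pair} $(X,X')$ is obtained by choosing $Q\in\D_j$ with probability $\mu_I(Q)$, and then taking two independent samples of $\mu_Q$. Let $B$ be a union of cubes of $\D_j$, and $w$ a unit vector. Chebyshev's inequality and Lemma \ref{lem:dir}(2), applied in each $Q\subset B$, give
\begin{equation}\label{eq:var}
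\E\big[\one_B(X)\ip{X-X',w}^2\big]\leq\theta\rho^{2j+2}
\quad\Longrightarrow\quad
\mu_I\{x\in B:|P_{V_j(x)}w|>c\}\leq2\theta.
\end{equation}

Let $q=2$ in case (H), and $q=d$ in case (C). For $r\in\R^q$ define a linear map $T_x(r)$ of $\R^d$, and vectors $e_k=e_k(x)$ for $2\leq k\leq q$, by
\begin{align*}
\text{(H)}\qquad&T_x(r)(v,t)=\rho^{r_1}\big(v,\ip{\nabla\vp(x),v}\big)+\rho^{r_2}te_2,&&e_2=(0,\dots,0,1),\\
\text{(C)}\qquad&T_x(r)v=\textstyle\sum_{k=1}^d\rho^{r_k}v_k\g^{(k)}(x),&&e_k=\g^{(k)}(x).
\end{align*}
Write $\rr(y,\sigma)=(y,y+\sigma,\dots,y+(q-1)\sigma)$. Let $x,x'\in I\in\D_i$, and let $X,X'\in I$ lie in one cube of $\D_j$, where $j\geq i$. Then
\begin{equation}\label{eq:taylor}
\norm{T_x(\rr(y,i))^{-1}T_{x'}(\rr(y,i))}\ll1,\qquad
\big|T_x(\rr(j,i))^{-1}(\g(X)-\g(X'))\big|\ll1.
\end{equation}
The first bound is Taylor's formula for the derivatives of $\g$. The second follows from it by integrating $D\g$ along the segment from $X'$ to $X$.

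Now set
\[
\Sigma_x(r)=\tau^2T_x(r)T_x(r)^t,\qquad
\norm{v}^2_{x,r}=\tau^2\ip{J(W;\Sigma_x(r))v,v},\qquad
h_k(x,r)=\rho^{2r_k}\norm{e_k}^2_{x,r}.
\]
By (E2), $\norm{v}_{x,r}$ is non-decreasing in $r$ and is at most $|T_x(r)^{-1}v|$. In particular $0\leq h_k\leq1$, and $h_k$ is non-decreasing in each $r_l$ with $l\neq k$. By (E1),
\begin{equation}\label{eq:deriv}
\frac{\partial}{\partial r_k}H(W;\Sigma_x(r))=(1-h_k(x,r))\log(1/\rho),\qquad2\leq k\leq q.
\end{equation}
Thus $h_k$ measures the entropy that $W$ lacks in the direction $e_k$.

\subsection{Most pairs of scales are good}
For $I\in\D_i$ with lower corner $x_I$, and $j\geq i$, let $\Sigma_{I,j}$ and $\norm{\cdot}_{I,j}$ be the covariance and the norm belonging to $x_I$ and $\rr(j+q+1,i)$. If $\rho$ is small, then \eqref{eq:taylor} gives $\Sigma_{I,j}\leq\Sigma_x(\rr(j+q,i))$ for $x\in I$. Hence
\begin{equation}\label{eq:compare}
\norm{\cdot}_{x,r}\leq\norm{\cdot}_{I,j}\qquad\text{if }x\in I\text{ and }r\leq\rr(j+q,i).
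\end{equation}
Call $(I,j)$ \emph{good} if an $(I,j)$-pair satisfies $\E\norm{\g(X)-\g(X')}^2_{I,j}\leq\tau^{-1/2}$.

\begin{prop}\label{prop:good}
For each $0\leq i\leq dN$,
\[
\sum_{j=i}^{dN}\mu\{x:(\D_i(x),j)\text{ is not good}\}\leq\theta N.
\]
\end{prop}
\begin{proof}
Let $\Sigma_*=\rho^{4d^2N}\Id$. For large $N$, it lies below all the covariances used in this section. Let $Y$ and $Y_I$ have laws $\g\mu$ and $\g\mu_I$. By (E3), the increments of entropy caused by successive summands decrease. So $\Delta(Y;\Sigma_*)\leq H(W+Y;\Sigma_*)/(p+1)$. By concavity and (E4),
\begin{equation}\label{eq:incr}
\sum_{I\in\D_i}\mu(I)\Delta(Y_I;\Sigma_*)\ll_\rho N/p.
\end{equation}
Put $\Delta_{I,j}=\Delta(Y_I;\Sigma_{I,j}/2)-\Delta(Y_I;\Sigma_{I,j})$. Since $\Sigma_{I,j+1}\leq\Sigma_{I,j}/2$, we have $\sum_{j=i}^{dN}\Delta_{I,j}\leq\Delta(Y_I;\Sigma_*)$. By \eqref{eq:taylor}, Lemma \ref{lem:fisher} applies to $(\g(X),\g(X'))$ with $a\ll_\rho1/\tau$. It gives
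\[
\E\norm{\g(X)-\g(X')}^2_{I,j}\ll_\rho\tau\Delta_{I,j}^{1/2}+\tau^{-1}.
\]
Sum over $j$ and average over $I$. By Cauchy--Schwarz and \eqref{eq:incr}, the result is $O_\rho(N\tau p^{-1/2}+N/\tau)=O_\rho(N/\tau)$. By Markov's inequality, the sum in the statement is $O_\rho(N\tau^{-1/2})$.
\end{proof}

\subsection{Tangential and normal entropy}
Let $\ell(\sigma)=\rr(\sigma+2L,\sigma)$, so that $\ell_k(\sigma)=2L+k\sigma$.

\begin{prop}\label{prop:stair}
We have
\[
\frac{H(W;\D_N)}{\log(1/\rho)}\geq sN+\int\sum_{k=2}^q\int_0^{N/k}k\,\big(1-h_k(x,\ell(\sigma))\big)\,d\sigma\,d\mu(x)-O(\kappa N).
\]
\end{prop}
\begin{proof}
Fix $x$. We follow $H(W;\Sigma_x(r))$ along a path through the points $\min\{\ell(aL),N\}$, $a=0,1,\dots$, the minimum being coordinatewise. After $O(1/\kappa)$ steps the path reaches $(N,\dots,N)$. The initial value is non-negative, and the final value is at most $H(W;\D_N)+O(1)$ by (E4). Each step has two parts.

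First keep $r_1$ fixed, and let $r_k=\min\{\ell_k(\sigma),N\}$ for $k\geq2$, as $\sigma$ runs over $[aL,(a+1)L]$. While $r_k$ moves, we have $r\leq\ell(\sigma)$ and $r_k=\ell_k(\sigma)$, so $h_k(x,r)\leq h_k(x,\ell(\sigma))$. By \eqref{eq:deriv}, these parts together contribute the integrals in the statement, up to $O(L)$.

Next raise $r_1$ from $y=(a+2)L$ to $y'=\min\{y+L,N\}$, provided $y<N$. Let $\Sigma\geq\Sigma'$ be the covariances before and after, and let $I=\D_y(x)$. Apply (E3), once as stated and once with the roles of the summands exchanged:
\begin{align*}
H(W;\Sigma')-H(W;\Sigma)&\geq H(W+Y_I;\Sigma')-H(W+Y_I;\Sigma)-\Delta(Y_I;\Sigma_*)\\
&\geq H(Y_I;\Sigma')-H(Y_I;\Sigma)-\Delta(Y_I;\Sigma_*).
\end{align*}
During this part, $y'\leq r_k\leq ky$ for $k\geq2$. The upper bound, and \eqref{eq:taylor} with $i=j=y$, show that $\Sigma^{-1/2}(Y_I-\g(x))$ is bounded. So $H(Y_I;\Sigma)\ll1$. The lower bound gives $\Sigma'\leq O(\tau^2\rho^{2y'})\Id$. As $\g$ is bi-Lipschitz, it follows that $H(Y_I;\Sigma')\geq H(\mu_I;\D_{y'})-O_\tau(1)$.

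Integrate over $x$, sum over $a$, and use \eqref{eq:incr}. The second parts contribute at least
\[
H(\mu;\D_N)-H(\mu;\D_{2L})-\kappa^{-1}\big(O_\tau(1)+O_\rho(N/p)\big).
\]
By the Frostman condition, this is at least $(s-O(\kappa))N\log(1/\rho)$.
\end{proof}

\section{Sums of scales on hypersurfaces: Proof of Theorem \ref{thm:sum}(1) and (2)}\label{sec:hyp}

Throughout this section we are in case (H). Define the set of scales at which $W$ has nearly full normal entropy by
\[
Z(x)=\big\{l\in\Z\cap[0,N):\ \rho^{2l}\norm{e_2}^2_{x,(l/2+L+1,\,l+2)}\leq\kappa\big\}.
\]
If $l\in Z(x)$ and $\ell_2(\sigma)\in[l,l+2]$, then $\ell(\sigma)\leq(l/2+L+1,l+2)$, and so $h_2(x,\ell(\sigma))\leq\kappa$. Proposition \ref{prop:stair} therefore gives
\begin{equation}\label{eq:HZ}
\frac{H(W;\D_N)}{\log(1/\rho)}\geq sN+\int\big|Z(x)+[0,2]\big|\,d\mu(x)-O(\kappa N).
\end{equation}

\subsection{Curvature adds scales}

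\begin{lem}\label{lem:grad}
Let $I\in\D_i$, $j\geq i+4L$ and $i+j<N$. Suppose that $(I,j)$ is good, and let $(X,X')$ be an $(I,j)$-pair. If $x,x'\in I$ and $i+j\notin Z(x)\cup Z(x')$, then
\[
\E\ip{\nabla\vp(x)-\nabla\vp(x'),X-X'}^2\ll\kappa^{-1}\tau^{-1/2}\rho^{2(i+j)}.
\]
\end{lem}
\begin{proof}
Put $l=i+j$ and $r=(l/2+L+1,l+2)$. Write $\g(X)-\g(X')=v+t_xe_2$, where
\[
v=\big(X-X',\ip{\nabla\vp(x),X-X'}\big),\qquad t_x=\vp(X)-\vp(X')-\ip{\nabla\vp(x),X-X'}.
\]
Since $r_1\leq j-L+1$, we have $\norm{v}_{x,r}\leq|T_x(r)^{-1}v|=o(1)$. Also $r\leq\rr(j+2,i)$. As $l\notin Z(x)$, \eqref{eq:compare} gives
\[
\kappa\rho^{-2l}\,\E t_x^2\leq\E\norm{t_xe_2}_{x,r}^2\leq2\tau^{-1/2}+o(1).
\]
The same bound holds for $t_{x'}$, and the quantity to be estimated is $\E(t_x-t_{x'})^2$.
\end{proof}

Partition each Grassmannian of $\R^n$ into finitely many sets, called \emph{colors}, of diameter at most $c$ in the metric $\norm{P_V-P_{V'}}$. Call $V$ and $V'$ \emph{coupled} if either $\dim V+\dim V'>n$, or they have the same color and $\dim V>m$. This relation depends only on the colors.

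\begin{lem}\label{lem:coupled}
For $x$ outside a set of measure $O(\kappa)$, the following hold.
\begin{enumerate}
\item There are $O(\kappa N^2)$ pairs $(i,j)$ such that $i+j<N$, $i+j\notin Z(x)$, and $V_i(x),V_j(x)$ are coupled.
\item If $\mu$ is $(\theta,c_0)$-transverse, there are $O(\kappa N)$ indices $j<N$ with $V_j(x)\neq\{0\}$ and $j\notin Z(x)$.
\end{enumerate}
\end{lem}
\begin{proof}
We first note that, if $c$ is small, there is $c_1>0$ depending only on $\g$ with the following property. For every Hessian $Q$ of $\vp$ and all coupled $V,V'$,
\begin{equation}\label{eq:paired}
\norm{P_{V'}QP_V}\geq c_1.
\end{equation}
Indeed, if $\dim V+\dim V'>n$, then $QV\cap V'\neq\{0\}$. If $\dim V>m$, then $V$ meets the positive spectral subspace of $Q$. So $\norm{P_VQP_V}\gg1$, and we may replace the left factor by $P_{V'}$ at a cost of $O(c)$.

Let $(I,j)$ be as in Lemma \ref{lem:grad}, with $i\geq L$. Suppose that $B=\{x\in I:i+j\notin Z(x)\}$ is non-empty. Fix $x'\in B$, and let $Q$ be the Hessian at $x'$. Let $w_1,\dots,w_n$ be an orthonormal eigenbasis of $\E[(X-X')(X-X')^t]$.

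If the eigenvalue of $w_a$ is at most $\theta\rho^{2j+2}$, then by \eqref{eq:var} we have $|P_{V_j(x)}w_a|\leq c$ outside a set of $\mu_I$-measure $2\theta$. If it is larger, Lemma \ref{lem:grad} gives
\[
|\ip{\nabla\vp(x)-\nabla\vp(x'),w_a}|\ll_{\kappa,\rho}\tau^{-1/4}\rho^i\qquad\text{for all }x\in B.
\]
Now $\nabla\vp(x)-\nabla\vp(x')=Q(x-x')+o(\rho^i)$. So for large $\tau$ and $N$, the set $B$ lies in the slab $|\ip{x-x',Qw_a}|\leq\rho^{i+1}|Qw_a|$. By Lemma \ref{lem:dir}(2), $|P_{V_i(x)}Qw_a|\ll c$ for $x\in B$ outside a set of $\mu_I$-measure $\theta$.

Thus, for $x\in B$ outside a set of $\mu_I$-measure $2n\theta$,
\[
\norm{P_{V_j(x)}QP_{V_i(x)}}\leq\sum_a|P_{V_j(x)}w_a|\,|P_{V_i(x)}Qw_a|\ll c.
\]
We fix $c$ so small that this contradicts \eqref{eq:paired}. Then these subspaces are not coupled.

By Proposition \ref{prop:good}, the number of pairs in (1) with $i\geq L$ and $j\geq i+4L$ therefore has mean $O(\theta N^2)$. By Markov's inequality it is at most $\kappa N^2$ outside a set of measure $O(\kappa)$. Up to symmetry, only $O(\kappa N^2)$ other pairs exist. This proves (1).

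For (2), take $I=[0,1)^n$ and $4L\leq j<N$ with $(I,j)$ good. If $\mu\{x:j\notin Z(x)\}>\theta$, then transversality and Lemma \ref{lem:grad} give $\E|X-X'|^2\leq\theta\rho^{2j+2}$ for large $\tau$. Apply \eqref{eq:var} to the coordinate vectors. Since $c<n^{-1/2}$, we get $V_j(x)=\{0\}$ outside a set of measure $2n\theta$. In either case,
\[
\mu\{x:V_j(x)\neq\{0\},\ j\notin Z(x)\}\leq2n\theta.
\]
We conclude as before, using Proposition \ref{prop:good} with $i=0$.
\end{proof}

\subsection{The extremal problem}
In the next lemma, $K_l$ represents the scales at which $\mu$ branches in at least $l$ dimensions.

\begin{lem}\label{lem:ext}
Let $0<\zeta<F_{n-2m}(s-m)$. There is $s_0<s$, depending only on $n,m,s,\zeta$, with the following property. Let $Z$ satisfy \eqref{eq:thin}. Let $(0,1)\supset K_1\supset\dots\supset K_n$ be finite unions of open intervals, such that $Z$ contains the intersections with $[0,1]$ of the sets
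\begin{equation}\label{eq:sums}
K_l+K_{n+1-l}\quad(1\leq l\leq n),\qquad\{2t:t\in K_{m+1}\}.
\end{equation}
Put $\beta(r)=\sum_l|K_l\cap[0,r]|$. Then $\beta(r)\leq s_0r$ for some $r\in[1/2,1]$.
\end{lem}
\begin{proof}
Write $n'=n-2m$, $s'=s-m>0$, $l'=n+1-l$ and $t_l=\inf(K_l\cup\{1\})$. The numbers $t_l$ are non-decreasing. By Lemma \ref{lem:mac}, $|K_l|+|K_{l'}|\leq1$, and
\begin{equation}\label{eq:pair}
|K_l\cap[0,1-t_{l'}]|+|K_{l'}\cap[0,1-t_l]|\leq\zeta\max\{1-t_l-t_{l'},0\}.
\end{equation}
If $n'=0$, then $\beta(1)\leq m<s$, and we are done.

Otherwise, let $k\in\{0,\dots,n'-1\}$ be maximal with $k\zeta<s'$, and put $j=n'-k-1$. We claim that
\[
j+(k+1)\zeta<2s'\qquad\text{and}\qquad j\leq k.
\]
If $j=0$, this follows from $\zeta<F_{n'}(s')\leq2s'/n'$. If $j>0$, then $s'\leq(k+1)\zeta<\max\{s',2s'-j\}$. This gives the first inequality, and then $j<(k+1)\zeta$ gives the second. Consequently
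\[
s_0:=m+\max\Big\{k\zeta,\ \frac{j+(k+1)\zeta}2\Big\}<s.
\]
By \eqref{eq:thin} and \eqref{eq:sums},
\begin{equation}\label{eq:double}
|K_{m+1}\cap[\tfrac12-u,\tfrac12]|\leq\zeta u\qquad\text{for }0\leq u\leq\tfrac12.
\end{equation}
Let $t=t_{m+k+1}$. If $t\geq1/2$, then \eqref{eq:double} gives $\beta(1/2)\leq(m+k\zeta)/2\leq s_0/2$.

Suppose now that $t<1/2$. Take $r=1-t$, and put $b_l=|K_l\cap[0,r]|+|K_{l'}\cap[0,r]|$. For $l\leq m+j$ we have $t_l\leq t\leq u$, where $u=t_{l'}$. So \eqref{eq:pair} gives
\[
b_l\leq\zeta(1-u)+|K_l\cap[1-u,r]|.
\]
In particular $b_l\leq r$, which we use for $l\leq m$. For $m<l\leq m+j$ we have the better bound
\[
b_l\leq\zeta/2+1/2-t.
\]
Indeed, if $u\leq1/2$, bound $|K_l\cap[1-u,r]|$ by $u-t$. If $u>1/2$, bound it by $\zeta(u-1/2)+1/2-t$, using \eqref{eq:double}.

The remaining $k-j+1$ indices, $m+j<l\leq m+k+1$, are permuted by $l\mapsto l'$. They all have $t_l\leq t$, and the last has $t_l=t$. For them \eqref{eq:pair} gives $b_l\leq\zeta(1-t_l-t_{l'})$. So they contribute at most $(k-j+1)\zeta/2-t\zeta$ to $\beta(r)$. Altogether,
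\begin{align*}
\beta(r)&\leq mr+j\Big(\frac\zeta2+\frac12-t\Big)+\frac{(k-j+1)\zeta}2-t\zeta\\
&=mr+(1-2t)\,\frac{j+(k+1)\zeta}2+t\cdot k\zeta\ \leq\ s_0r.\qedhere
\end{align*}
\end{proof}

\subsection{Removal of exceptional pairs, and conclusion}
Let $F=D-s$. By \eqref{eq:HZ}, the bound \eqref{eq:goal} follows once we show that
\[
\big|Z(x)+[0,2]\big|\geq(F-\e/4)N
\]
for every $x$ satisfying \eqref{eq:dim} and the conclusions of Lemma \ref{lem:coupled}. Suppose that this fails for one such $x$. Then $\zeta=F-\e/8$ lies in $(0,1)$. Let $\omega>0$ be small in terms of $n,m,s,\e$.

For each coupled pair of colors, apply Theorem \ref{thm:green} in $\Z/2N\Z$. The sets $A$ and $B$ consist of the indices $i<N$ for which $V_i(x)$ has the respective color, and $C$ is the complement of $Z(x)$ in $\Z\cap[0,N)$. The number of colors does not depend on $\kappa$. So for small $\kappa$ we obtain sets $E_1,E_2$ of at most $\omega N$ integers each, with the following property. If $i,j\notin E_1$, $i+j<N$, and $V_i(x),V_j(x)$ are coupled, then $i+j\in Z(x)\cup E_2$. This includes the case $i=j$. Put
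\[
K_l=\bigcup_{\substack{0\leq i<N,\ i\notin E_1\\ \dim V_i(x)\geq l}}\Big(\frac iN,\frac{i+1}N\Big),\qquad
Z=\frac1N\big((Z(x)\cup E_2)+[0,2]\big).
\]
Then $Z$ contains the intersections with $[0,1]$ of the sets \eqref{eq:sums}. By \eqref{eq:dim} and our assumption,
\begin{equation}\label{eq:beta}
\beta(r)\geq sr-O(\omega)\quad\text{for }r\in[0,1],\qquad|Z\cap[0,1]|\leq\zeta-\e/16.
\end{equation}

Let $z\in[0,1]$ minimize $|Z\cap[0,z]|-\zeta z$. The minimum is at most $-\e/16$, so $z\geq\e/16$. By minimality, $z^{-1}Z$ satisfies \eqref{eq:thin}. In case (1), apply Lemma \ref{lem:ext} to $z^{-1}Z$ and the sets $z^{-1}K_l\cap(0,1)$. It gives $r\in[\e/32,1]$ with $\beta(r)\leq s_0r$. For small $\omega$ this contradicts \eqref{eq:beta}.

In case (2) we make one change before choosing $z$. Add to $E_2$ the index $0$ and the $O(\kappa N)$ indices from Lemma \ref{lem:coupled}(2), and add $(0,1/N)$ to every $K_l$. The inclusions for \eqref{eq:sums} and the bounds \eqref{eq:beta} persist, and now $\inf K_l=0$ for all $l$. After rescaling by $z^{-1}$, apply Lemma \ref{lem:mac} to each pair $K_l,K_{n+1-l}$ and sum over $l$. This gives $\beta(z)\leq n\zeta z/2$. As $n\zeta/2\leq s-n\e/16$, we again contradict \eqref{eq:beta}. \qed

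\section{Transport of entropy on curves: Proof of Theorem \ref{thm:sum}(3)}\label{sec:curve}

We are now in case (C), with $s>1/2$. Let $S(x)$ be the union of the intervals $[i,i+1)$ with $0\leq i<dN$ and $V_i(x)=\R$.

\subsection{Pairs of branching scales}

\begin{lem}\label{lem:SS}
Let $I\in\D_i$, $i\geq L$ and $j\geq i+L$, and suppose that $(I,j)$ is good. For $x\in I$ outside a set of $\mu_I$-measure $O(\theta)$, the following holds. If $i,j\in S(x)$, then $h_k(x,\rr(y,\sigma))\ll\kappa$ for all $k\geq2$ and $(y,\sigma)\in[j,j+1]\times[i,i+1]$.
\end{lem}
\begin{proof}
Let $T=T_{x_I}(\rr(j,i))$, and consider the quadratic form $v\mapsto\norm{Tv}^2_{I,j}$. If its eigenvalues are at most $\kappa$, then \eqref{eq:compare} and \eqref{eq:taylor} give, for all $x\in I$,
\[
h_k(x,\rr(y,\sigma))\leq\norm{\rho^{j+(k-1)i}\g^{(k)}(x)}_{I,j}^2\ll\kappa.
\]

Otherwise $\norm{Tv}^2_{I,j}\geq\kappa\ip{v,w}^2$ for some unit vector $w$ and all $v$. We show that then $\mu_I\{x:i,j\in S(x)\}\ll\theta$. Let $(X,X')$ be an $(I,j)$-pair, and $u=\rho^{-i}(X-x_I)\in[0,1)$. Taylor's formula gives
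\[
\ip{T^{-1}(\g(X)-\g(X')),w}=\rho^{-j}(X-X')P(u)+o(1),\qquad P(u)=\sum_{k=1}^d\frac{w_ku^{k-1}}{(k-1)!}.
\]
Since $(I,j)$ is good, $\E[(X-X')^2P(u)^2]\ll\kappa^{-1}\tau^{-1/2}\rho^{2j}$. By factoring $P$, we see that $|P|\gg\rho^{d-1}$ on $[0,1]$ outside at most $d-1$ intervals of length $\rho$. Let $B$ be the union of the intervals of $\D_j$ in $I$ on which $u$ avoids them.

For large $\tau$, \eqref{eq:var} gives $\mu_I\{x\in B:j\in S(x)\}\leq2\theta$. The set $I\setminus B$ is covered by $d-1$ intervals of length $2\rho^{i+1}$. So Lemma \ref{lem:dir}(2) gives $\mu_I\{x\notin B:i\in S(x)\}\leq d\theta$.
\end{proof}

Consider the triangle
\[
\Omega=\{(y,\sigma):\sigma\geq0,\ y\geq\sigma+2L,\ y+(d-1)\sigma\leq dN\}.
\]
For given $x$, write $S=S(x)$ and $f_k(y,\sigma)=h_k(x,\rr(y,\sigma))$. The part of $\Omega$ with $\sigma<L$ has area $O(\kappa N^2)$. By Lemma \ref{lem:SS}, Proposition \ref{prop:good}, Markov's inequality and \eqref{eq:dim}, all $x$ outside a set of measure $O(\kappa)$ satisfy
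\begin{align}
\iint_\Omega\one_S(y)\one_S(\sigma)\sum_{k=2}^df_k\,dy\,d\sigma&\ll\kappa N^2,\label{eq:small}\\
|S\cap[0,z]|&\geq sz-O(\kappa N)\qquad\text{for }0\leq z\leq dN.\label{eq:dense}
\end{align}
Fix such an $x$. By Proposition \ref{prop:stair}, the bound \eqref{eq:goal} follows once we prove
\begin{equation}\label{eq:curvegoal}
\int_0^{N/2}f_k(\sigma+2L,\sigma)\,d\sigma\ll\sqrt\kappa\,N\qquad\text{for }2\leq k\leq d.
\end{equation}

\subsection{Weights from convex paths}
For $2\leq k\leq d$, $y\in\R$ and $\sigma\geq0$, define
\[
w_k(y,\sigma)=\inf_\lambda\int_0^\sigma\one_S(t)\one_S(y_\lambda(t))\,dt,\qquad y_\lambda(t)=y+\int_t^\sigma\lambda.
\]
The infimum is over all non-increasing functions $\lambda:[0,\sigma]\to[k-1,d-1]$. Clearly $0\leq w_2\leq\dots\leq w_d$. Put $D_k=\partial_\sigma-(k-1)\partial_y$.

\begin{lem}\label{lem:weights}
Each $w_k$ is Lipschitz, and $D_kw_k\leq\one_S(y)\one_S(\sigma)$ almost everywhere. Moreover, for $0\leq\sigma\leq N/2$,
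\[
(d-1)\,w_k(\sigma+2L,\sigma)\geq(2s-1)\sigma-O(\kappa N).
\]
\end{lem}
\begin{proof}
The set $S$ has finitely many endpoints, and the paths have speed at least $1$. Translating a path thus shows that $w_k$ is Lipschitz in $y$. Any admissible path may be shortened, or prolonged at speed $k-1$. This gives the Lipschitz property in $\sigma$, and prolongation gives the bound on $D_kw_k$.

Now let $y=\sigma+2L$, let $\lambda$ be admissible, and put $z=y_\lambda(0)$. Then $y+\sigma\leq z\leq dN$. We have
\begin{align*}
(d-1)\int_0^\sigma\one_S(t)\one_S(y_\lambda(t))\,dt&\geq\int_0^\sigma\lambda(t)\big(\one_S(t)+\one_S(y_\lambda(t))-1\big)\,dt\\
&=\int_0^\sigma(\lambda-1)\one_S+|S\cap[0,\sigma]|+|S\cap[y,z]|-(z-y).
\end{align*}
The function $\lambda-1$ is bounded, non-negative and non-increasing. So by \eqref{eq:dense}, the first term is at least $s(z-y-\sigma)-O(\kappa N)$. The next two add up to at least $|S\cap[0,z]|-2L\geq s(z-y+\sigma)-O(\kappa N)$. The total is at least $(2s-1)(z-y)-O(\kappa N)$.
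\end{proof}

\begin{proof}[\textbf{Proof of \eqref{eq:curvegoal}}]
Write $\partial_l=\partial/\partial r_l$. The chain rule gives $D_kf_k=\sum_{l=1}^d(l-k)\partial_lh_k$. Recall that $\partial_lh_k\geq0$ for $l\neq k$. By \eqref{eq:deriv}, also $\partial_lh_k=\partial_kh_l$ for $k,l\geq2$. The terms with $l=1$ are non-positive, so
\[
\sum_{k=2}^dw_kD_kf_k\leq\sum_{2\leq k<l\leq d}(l-k)(w_k-w_l)\,\partial_lh_k\leq0.
\]
By Lemma \ref{lem:weights}, it follows that almost everywhere
\[
\sum_{k=2}^dD_k(w_kf_k)\leq\one_S(y)\one_S(\sigma)\sum_{k=2}^df_k.
\]
Integrate over $\Omega$ and use the divergence theorem. The side $\sigma=0$ contributes nothing, since $w_k=0$ there. The side $y+(d-1)\sigma=dN$ contributes $\sum_k(d-k)\int w_kf_k\,d\sigma\geq0$. The side $y=\sigma+2L$ contributes $\sum_kk\int w_kf_k\,d\sigma$. Hence by \eqref{eq:small},
\[
\int_0^{N/2}(w_kf_k)(\sigma+2L,\sigma)\,d\sigma\ll\kappa N^2.
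\]
For small $\kappa$, Lemma \ref{lem:weights} gives $w_k(\sigma+2L,\sigma)\gg\sqrt\kappa N$ when $\sqrt\kappa N\leq\sigma\leq N/2$. Since $f_k\leq1$, this proves \eqref{eq:curvegoal}, and completes the proof of Theorem \ref{thm:sum}.
\end{proof}

\section{Sharpness of the exponents}\label{sec:sharp}

All our examples come from one construction. A \emph{profile} is a list of possibly empty intervals $U_l=(a_l,b_l]\subset(0,1]$, $1\leq l\leq n$, such that
\[
\sum_l|U_l\cap[0,r]|\geq sr\quad\text{for }r\in[0,1],\qquad\sum_l|U_l|=s.
\]
Let $L_t=t!$. Define a random point of $[0,1]^n$ with independent binary digits as follows. The $i$-th digit of the $l$-th coordinate is uniform if $(i-1,i]$ meets $L_t+(L_{t+1}-L_t)U_l$ for some $t\geq1$, and is zero otherwise. The law $\mu$ of this point is $s$-Frostman. Let $A=\supp\mu$.

Take $\delta=2^{-L_{t+1}}$, and let $t\to\infty$ with $p$ fixed. The first $L_t$ digits take $\delta^{-o(1)}$ values. In each coordinate, the digits from $L_t+1$ to $L_{t+1}$ form an arithmetic progression of length $\delta^{-|U_l|-o(1)}$. Hence $N_\delta(pA)\leq\delta^{-s-o(1)}$, and in particular $\dim_HA=s$.

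Let $A_t\subset A$ consist of the points whose first $L_t$ digits vanish. It has mass $\delta^{o(1)}$. Suppose that, for every $p$,
\begin{equation}\label{eq:example}
N_\delta(p\,\g(A_t))\leq\delta^{-D-o(1)}.
\end{equation}
Then Cauchy--Schwarz gives $s_\delta((\g\mu)^{*p})\geq\delta^{D+o(1)}$. By \eqref{eq:planch}, $\g\mu$ does not flatten to any dimension larger than $D$.

\subsection{Lattices}
Take $U_l=(0,s/n]$ for all $l$. For any Lipschitz graph $\g$ over $[0,1]^n$ in $\R^d$, we have $N_\delta(p\,\g(A))\leq\delta^{-s-(d-n)-o(1)}$. A short arc of a curve is such a graph up to similarity, so Theorem \ref{thm:curve} is sharp. So is Theorem \ref{thm:hyp} whenever $D=s+1$.

On the paraboloid, $|x|^2$ lies within $O(\delta)$ of a lattice of spacing $\delta^{2s/n+o(1)}$ for all $x\in A$. Hence also $N_\delta(p\,\g(A))\leq\delta^{-s-2s/n-o(1)}$. So $E=\g(A)$ gives equality in Theorem \ref{thm:haus}.

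\subsection{Lattices with flat directions}
Let
\[
\vp(x)=\sum_{l=1}^mx_lx_{m+l}+\sum_{l>2m}x_l^2.
\]
If $s\leq m$, take $U_l=(0,s/m]$ for $l\leq m$, and $U_l=\emptyset$ otherwise. Then $\vp=0$ on $A$, and \eqref{eq:example} holds with $D=s$.

It remains to treat the case $0<F<1$, where $F=F_{n'}(s')$, $n'=n-2m$ and $s'=s-m$. Choose $k$ with $kF=\max\{s',2s'-n'+k\}$. Then $0\leq s'-kF/2\leq(n'-k)/2$. So $s'=kF/2+(n'-k)\alpha$ for some $\alpha\in[0,1/2]$. Take
\[
U_l=\begin{cases}
(0,1]&l\leq m,\\
\emptyset&m<l\leq2m,\\
(0,F/2]&2m<l\leq2m+k,\\
(1/2,1/2+\alpha]&l>2m+k.
\end{cases}
\]
The function $\sum_l|U_l\cap[0,r]|-sr$ is concave on each half of $[0,1]$. It vanishes at $0$ and $1$, and is non-negative at $1/2$ because $kF\geq s'$. So this is a profile.

On $A_t$, the first sum in $\vp$ vanishes. The last $n'-k$ coordinates are $O(\delta^{1/2})$, so they contribute $O(\delta)$ to $\vp$. The $k$ coordinates before them lie within $O(\delta)$ of a lattice of spacing $\delta^{F/2+o(1)}$. Thus $\vp(A_t)$ lies within $O(\delta)$ of a lattice of spacing $\delta^{F+o(1)}$. This gives \eqref{eq:example} with $D=s+F$, and completes the proof of Theorem \ref{thm:hyp}. \qed

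\end{document}
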